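\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}\,|#1|^2{:}}
\newcommand{\sh}{\sharp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}

\title[Gibbs dynamics on $\R^3$]{Infinite volume Gibbs dynamics for the three-dimensional Hartree equation}
\author{Claude}
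\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the renormalised Hartree equation on $\R^3$ with a smooth repulsive interaction, without trap or spatial cutoff. Its Gibbs states are carried by distributions which do not decay and have infinite mass in every ball. We show that each thermodynamic limit of the periodic Gibbs measures is invariant under a global deterministic flow, for any chemical potential. This flow is unique among statistically homogeneous solutions, and the periodic dynamics converge to it. For Schr\"odinger equations, translation invariant Gibbs flows in infinite volume were known in dimension one, by the works of Bourgain and Bringmann--Staffilani.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with the equation
\begin{equation}\label{hartree}
\left\{
\begin{aligned}
&i\partial_tu=Hu+V[u]\,u,\qquad (t,x)\in\R\times\R^3,\\
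&u(0)=f,
\end{aligned}
\right.
\end{equation}
where
\[
H=1-\Delta,\qquad V[u]=W*\wick u-\kappa .
\]
Here $\kappa\in\R$ is a chemical potential, the Wick square $\wick u$ is defined below, and the interaction satisfies the following condition.

\begin{assumption}\label{ass}
$W$ is a nonzero Schwartz function on $\R^3$, with $W\ge0$ and $\widehat W\ge0$.
\end{assumption}

We take $f$ in thermal equilibrium on the whole space. Then $f$ does not decay and is locally no better than $H^{-1/2-}$. Since waves of frequency $N$ travel at speed $2N$, the potential at the origin depends at once on the data at all distances. The question is whether $f$ determines a solution.

\subsection{Previous results}

On tori, the invariance of Gibbs measures for Schr\"odinger equations was established by J.~Bourgain \cite{B94,B96}. He treated the Hartree equation on $\T^3$ in \cite{B97}, and Y.~Deng, A.~Nahmod and H.~Yue \cite{DNY} allowed more singular interactions. Recently P.~T.~Nam, R.~Zhu and X.~Zhu \cite{NZZ} proved, on $\T^2$ and $\T^3$, uniqueness among solutions whose law is dominated by the Gibbs measure. These measures are the classical field limits of the Bose gas \cite{LNR,FKSS}.

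The infinite volume problem was taken up by Bourgain \cite{B00}, who constructed the Gibbs flow of the cubic equation on $\R$. B.~Bringmann and G.~Staffilani \cite{BS} reached the quintic equation on $\R$. Compactness gives solutions in more cases, see F.~Cacciafesta and A.-S.~de Suzzoni \cite{CdS} on the line and N.~Barashkov and P.~Laarne \cite{BL} on the plane, but it does not show that they are functions of their initial data. We know of no construction in the literature of a translation invariant Gibbs flow for a nonlinear Schr\"odinger equation on $\R^3$.

There is also a theory of the Hartree equation near homogeneous states in which the potential is $W*\E|u|^2$, see \cite{LS,CodS}. In that model the equilibrium potential is constant. In \eqref{hartree} it is a random field which grows at infinity.

\subsection{The Gibbs measures}

Fix a radial $\chi\in C_c^\infty(\{|x|<2\};[0,1])$ equal to $1$ on the unit ball. Set $\chi_N(k)=\chi(k/N)$ and $P_N=\chi_N(-i\nabla)$. For $10\le L<\infty$ let $\mu_L$ be the law of
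\[
Z_L(x)=L^{-3/2}\sum_{k\in(2\pi/L)\Z^3}\frac{\gamma_k}{\jb k}\,e^{ik\cdot x},
\]
where the $\gamma_k$ are independent standard complex Gaussians. Let $\mu_\infty$ be the law of $Z_\infty=H^{-1/2}\xi$, with $\xi$ a complex white noise on $\R^3$. We regard distributions on $\T_L^3=(\R/L\Z)^3$ as periodic distributions on $\R^3$. All our measures then live on
\[
\X=\{u:\ \jb x^{-3}u\in H^{-4}(\R^3)\}.
\]
For $L\le\infty$ put $\sigma_{N,L}=\E|P_NZ_L(0)|^2$ and
\begin{equation}\label{defV}
V_N[u]=W*\big(|P_Nu|^2-\sigma_{N,L}\big)-\kappa,\qquad V[u]=\lim_{N=2^j\to\infty}V_N[u].
\end{equation}
The value of $L$ will be clear from the context.

For finite $L$, each Fourier coefficient of $|P_Nu|^2-\sigma_{N,L}$ converges in $L^2(\mu_L)$, and this defines $\wick u$. The periodic Gibbs measure is
\[
d\rho_L=\mathcal Z_L^{-1}\exp\Big(-\frac12\int_{\T^3_L}(W*\wick u)\,\wick u+\kappa\int_{\T^3_L}\wick u\Big)\,d\mu_L .
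\]
Its density is bounded for each $L$, because $\widehat W\ge0$ and $\widehat W(0)>0$.

We call \emph{Gibbs state} any weak limit $\rho$ on $\X$ of a sequence $\rho_{L_j}$ with $L_j\to\infty$. Proposition \ref{static} shows that Gibbs states exist. It also shows that the limit \eqref{defV}, with $L=\infty$, exists $\rho$-almost surely in $C^\infty(\R^3)$.

\begin{defi}
A random field is \emph{homogeneous} if its law is invariant under the translations of $\R^3$. Let $\rho$ be a Gibbs state or one of the $\rho_L$. A \emph{$\rho$-solution} is a homogeneous random element $u$ of $C(\R;\X)$ such that $u(t)$ has law $\rho$ for each $t$, and which almost surely satisfies $i\partial_tu=Hu+V[u]u$ in the sense of distributions.
\end{defi}

A $\rho$-solution may a priori contain randomness which is not in $u(0)$.

\subsection{The main results}

\subsubsection{Uniqueness}

\begin{theo}\label{thm1}
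Let $W$ satisfy Assumption \ref{ass}, let $\kappa\in\R$ and let $\rho$ be a Gibbs state. Let $u,u'$ be $\rho$-solutions on the same probability space, such that the pair $(u,u')$ is homogeneous. If $u(0)=u'(0)$ almost surely, then $u=u'$ almost surely.
\end{theo}

\subsubsection{The flow and the thermodynamic limit}

\begin{theo}\label{thm2}
Let $W$ satisfy Assumption \ref{ass}, let $\kappa\in\R$ and let $\rho$ be a Gibbs state. There is a Borel map $\Phi:\X\to C(\R;\X)$, $f\mapsto(\Phi_tf)_{t\in\R}$, with the following properties.
\begin{enumerate}
\item[(i)] For $\rho$-almost every $f$, the path $\Phi f$ is a global solution of \eqref{hartree}.
\item[(ii)] Each $\Phi_t$ preserves $\rho$. For all $s,t\in\R$ and $y\in\R^3$, we have $\rho$-almost surely $\Phi_{t+s}f=\Phi_t\Phi_sf$ and $\Phi_t(f(\cdot+y))=(\Phi_tf)(\cdot+y)$.
\item[(iii)] Every $\rho$-solution $u$ equals $\Phi(u(0))$ almost surely.
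\item[(iv)] Suppose that $L_j\to\infty$ and $\rho_{L_j}\to\rho$, and let $u_j$ be $\rho_{L_j}$-solutions. Then $u_j$ converges in law in $C(\R;\X)$ to $\Phi f$, where $f$ has law $\rho$. If $u_j(0)\to f$ in probability, then $u_j\to\Phi f$ in probability.
\end{enumerate}
\end{theo}

\begin{rema}
There is no smallness condition on $W$ or $\kappa$, and we do not need the Gibbs state to be unique. Any limit point of the Galerkin dynamics on $\T_L^3$ is a $\rho_L$-solution, see Appendix \ref{app}.
\end{rema}

\begin{rema}
Uniqueness is proved in the homogeneous class only. The smoothness of $W$ is used throughout, and we make no claim about the cubic equation $W=\delta_0$.
\end{rema}

\begin{rema}
As in \cite{B00,BS}, we play an error $N^{-c}$ against a Gronwall factor $e^{Ct\log N}$. There the rate is the supremum of the nonlinear potential. Here the frequencies below $N$ carry a mass $N$ per unit volume, so a direct estimate gives the rate $N$. We reduce it to $\log N$ as follows. The response of the density to a change of potential is a commutator, which we bound by integrals of the force along straight lines. These are controlled by the integrals of the momentum distribution over \emph{planes}, as in velocity averaging \cite{GLPS}. The integral of $\jb k^{-2}\mathbf 1_{|k|\le N}$ over a plane is $O(\log N)$.

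Taking the potential as the unknown is a known device \cite{LS,CodS}. On the torus it is combined with a commutator identity in \cite{NZZ}. That argument uses absolutely convergent Fourier series for the potential, which are not available on $\R^3$.
\end{rema}

\subsection{Notations and plan of the paper}

Implicit constants may depend on $W$, $\kappa$, $\chi$ and on orders of differentiation. They do not depend on $L$, $N$, or the parameters $p,\ell,\eps$ introduced below. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, and $\jb{\cdot,\cdot}$ is antilinear in its first argument.

Points of phase space are $z=(x,k)\in\R^6$. We use the coherent states $g_z(y)=\pi^{-3/4}e^{ik\cdot y-|y-x|^2/2}$ and the coefficients
\[
c_F(z)=\jb{g_z,F},\qquad F=(2\pi)^{-3}\int c_F(z)\,g_z\,dz .
\]
If $\Op(a)$ is the Weyl quantisation of $a$, then for every integer $r$
\begin{equation}\label{matrix}
|\jb{g_z,\Op(a)g_{z'}}|\lesssim_r\jb{z-z'}^{-r}\sum_{|\alpha|\le2r}\int\jb{z''-z}^{-r}|\partial^\alpha a(z'')|\,dz''.
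\end{equation}
This follows by integration by parts, since the Wigner function of $(g_z,g_{z'})$ is a Gaussian centred at $(z+z')/2$ times a plane wave of frequency $|z-z'|$. Finally we set
\[
\eta_N(k)=\jb{k/N}^{-10}.
\]

Section \ref{sec2} contains the estimates on the Gibbs states, all at a fixed time. Section \ref{sec3} is devoted to the commutator bound. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec4} and \ref{sec5}. The appendix constructs two stationary processes in finite volume.

\section{Stochastic estimates}\label{sec2}

We use three standard Gaussian facts, for $p\ge2$. A Gaussian variable satisfies $\|X\|_p\lesssim\sqrt p\,\|X\|_2$. A polynomial of degree two in Gaussian variables satisfies $\|X\|_p\lesssim p\|X\|_2$. If $X$ is a centred Gaussian vector in a Hilbert space whose covariance is at most $s^2$, then $\|X\|-\E\|X\|$ has $L^p$ norm $\lesssim s\sqrt p$.

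In particular, for $Z=Z_L$,
\begin{equation}\label{gauss}
\begin{gathered}
\|c_Z(x,k)\|_p\lesssim\sqrt p\,\jb k^{-1},\qquad\|\partial^\alpha V[Z](x)\|_p\lesssim p,\\
\|\partial^\alpha(V_N[Z]-V[Z])(x)\|_2\lesssim N^{-1/2}.
\end{gathered}
\end{equation}
Indeed, the square of the last norm is
\[
L^{-6}\sum_{k,k'}|\widehat{\partial^\alpha W}(k-k')|^2\,\frac{|1-\chi_N(k)\chi_N(k')|^2}{\jb k^2\jb{k'}^2}\lesssim\frac1N ,
\]
and the variance of $\partial^\alpha V[Z](x)$ is computed in the same way.

\subsection{Bounds uniform in the volume}

\begin{prop}\label{static}
The family $(\rho_L)_{L\ge10}$ is tight on $\X$. Let $\rho=\rho_L$, or let $\rho$ be a Gibbs state and $L=\infty$. There is a homogeneous pair $(Z,h)$ such that $Z$ has law $\mu_L$, $u=Z+h$ has law $\rho$, and for $p\ge2$
\begin{align}
\Big\|\int\jb x^{-4}|h|^2dx\Big\|_p&\lesssim p,\label{s1}\\
\|\partial^\alpha V[u](x)\|_p&\lesssim p,\label{s2}\\
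\|c_h(x,k)\|_p&\lesssim p^{3/2}\jb k^{-2},\label{s3}\\
\|\partial^\alpha(V_N[u]-V[u])(x)\|_2&\lesssim N^{-1/2}.\label{s4}
\end{align}
\end{prop}

The proof uses a stationary Langevin coupling and a weighted energy estimate, in the manner of \cite{GH}. The linear growth in $p$ in \eqref{s1} and \eqref{s2} is what we need later.

\begin{proof}
Let first $L<\infty$. Lemma \ref{finite} gives a pair $(Z(t),h(t))$, stationary in $t$ and homogeneous in $x$, with the required laws, such that
\begin{equation}\label{heat}
\partial_th+Hh=-Vu,\qquad V=V[u],\quad u=Z+h .
\end{equation}
All moments of $\|h(t)\|_{H^1(\T^3_L)}$ are finite.

\smallskip
$\bullet$ \emph{Proof of \eqref{s1}.} For $n\in\Z^3$ let $B_n$ be the ball of centre $n$ and radius $2$. Set
\begin{gather*}
m_n=\|h\|_{L^2(B_n)}^2,\qquad e_n=\|h\|^2_{H^1(B_n)},\qquad\zeta_n=1+\|V[Z]\|_{C^1(B_n)},\\
b_n=\sup\{|\jb{Z,\psi h}|:\ \psi\in C_c^\infty(B_n),\ \|\psi\|_{C^1}\le1\}.
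\end{gather*}
By \eqref{gauss} and Sobolev embedding, $\|\zeta_n\|_p\lesssim p$.

Let $\Delta_K$, $K=1,2,4,\dots$, be the sharp dyadic frequency projectors, and put $Z_n=\chi((\cdot-n)/2)Z$. In $L^2(\R^3)$ the Gaussian vector $\Delta_KZ_n$ has mean square norm $\lesssim K$ and covariance $\lesssim K^{-2}$. Hence
\[
\|\Delta_KZ_n\|_{L^2}\le CK^{1/2}+K^{-1}t_{n,K},\qquad t_{n,K}\ge0,\quad\|t_{n,K}\|_p\lesssim\sqrt p .
\]
Put $t_n=\sum_KK^{-1}t_{n,K}$. Since $\sum_KK^{1/2}\|\Delta_KF\|_{L^2}\lesssim\|F\|_{L^2}^{1/2}\|F\|_{H^1}^{1/2}$, we obtain
\begin{equation}\label{bn}
b_n\lesssim(m_ne_n)^{1/4}+t_nm_n^{1/2},\qquad\|t_n\|_p\lesssim\sqrt p .
\end{equation}

Write $V=V^0+W*|h|^2$, with $V^0=V[Z]+2W*\re(\overline Zh)$. A partition of unity gives
\begin{align*}
\|V^0\|_{C^1(B_n)}&\lesssim\zeta_n+\sum_{n'}\jb{n-n'}^{-20}b_{n'},\\
\|W*|h|^2\|_{C^1(B_n)}&\lesssim\sum_{n'}\jb{n-n'}^{-20}m_{n'} .
\end{align*}
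Let $w=\jb x^{-4}$ and $Y=\int_{\R^3}w|h|^2$. For a sequence $a$ write $|a|_w^2=\sum_nw(n)a_n^2$. Equation \eqref{heat} gives
\begin{multline*}
\frac12Y'+\int w\big(|\nabla h|^2+|h|^2\big)+\int w|h|^2\,W*|h|^2\\
=\frac12\int\Delta w\,|h|^2-\int wV^0|h|^2-\re\jb{Z,wVh}.
\end{multline*}
Since $W\ge0$ and $W(0)>0$, the quartic term is $\gtrsim|m|_w^2$, as one sees by cutting space into small cubes. The right-hand side is $\lesssim(|\zeta|_w+|b|_w)(|m|_w+|b|_w)$. Therefore
\[
Y'+c\sum_nw(n)e_n+c|m|_w^2\le C|\zeta|_w^2+C|b|_w^2 .
\]
By \eqref{bn} and Young's inequality, $b_n^2\le\beta(e_n+m_n^2)+C_\beta(1+t_n^4)$ for every $\beta>0$. Also $Y\lesssim|m|_w$, because $w$ is summable. We arrive at
\[
Y'+cY^2\le G,\qquad G=C\sum_nw(n)(\zeta_n^2+t_n^4),\qquad\|G\|_p\lesssim p^2 .
\]
Multiply by $Y^{2p-2}$, integrate over a unit time interval and use stationarity. This gives $c\,\E Y^{2p}\le\E GY^{2p-2}$, hence $\|Y\|_{2p}^2\lesssim\|G\|_p$, which is \eqref{s1}.

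\smallskip
$\bullet$ \emph{Proof of \eqref{s2} and \eqref{s3}.} The number
\[
A=1+\sup_{p\ge2}\ p^{-1}\sum_{|\alpha|\le40}\|\partial^\alpha V(0)\|_p
\]
is finite, because $\rho_L$ has a bounded density. We must bound it uniformly in $L$.

By homogeneity, the norms of $c_h(x,k)$ and $c_u(x,k)$ do not depend on $x$. We have $h(0)=-\int_0^\infty e^{-sH}(Vu)(-s)\,ds$. Apply \eqref{matrix} with $r=20$ to $e^{-sH}$ and to $V$. With H\"older's inequality this gives
\[
\|c_h(0,k)\|_p\lesssim Ap\,\jb k^{-2}\int\jb{k-k'}^{-10}\|c_u(0,k')\|_{2p}\,dk'.
\]
By \eqref{gauss} and \eqref{s1}, $\|c_u\|_p\lesssim\sqrt p$. Two applications of the last inequality, with $c_u=c_Z+c_h$, yield
\begin{align}
\|c_h(x,k)\|_p&\lesssim Ap^{3/2}\jb k^{-2},\label{it1}\\
\|c_h(x,k)\|_p&\lesssim Ap^{3/2}\jb k^{-3}+A^2p^{5/2}\jb k^{-4}.\label{it2}
\end{align}

Let $\psi=(\partial^\alpha W)(-\,\cdot)$. Then
\[
\partial^\alpha V(0)=\partial^\alpha V[Z](0)+\jb{h,\psi h}+2\re\jb{Z,\psi h}.
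\]
The first two terms have $L^p$ norm $\lesssim p$. For the third, \eqref{matrix} gives
\[
|\jb{Z,\psi h}|\lesssim\iint\jb x^{-10}\jb{z-z'}^{-20}|c_Z(z)|\,|c_h(z')|\,dz\,dz'.
\]
We split this integral at $|k|=K:=Ap$. The part $|k|\le K$ is
\[
\lesssim Y^{1/2}\Big(\int_{|k|\le K}\jb x^{-10}|c_Z|^2dz\Big)^{1/2}.
\]
The last factor is the norm of a Gaussian vector with mean square norm $\lesssim K$ and bounded covariance. So this part has $L^p$ norm $\lesssim\sqrt p\,(\sqrt K+\sqrt p)\lesssim A^{1/2}p$. By \eqref{it2}, the part $|k|>K$ has $L^p$ norm
\[
\lesssim Ap^2K^{-1}+A^2p^3K^{-2}=2p.
\]
Hence $\|\partial^\alpha V(0)\|_p\lesssim A^{1/2}p$ for every $\alpha$. It follows that $A\lesssim A^{1/2}$, so $A\lesssim1$. This proves \eqref{s2} and \eqref{s3}.

\smallskip
$\bullet$ \emph{Proof of \eqref{s4}.} In view of \eqref{gauss}, it remains to bound $\jb{F,(\psi-P_N\psi P_N)h}$ for $F=Z$ and $F=h$. By \eqref{matrix},
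\[
|\jb{g_z,(\psi-P_N\psi P_N)g_{z'}}|\lesssim\jb x^{-10}\jb{z-z'}^{-20}\min(1,\jb k/N)^2 .
\]
By \eqref{it2}, the $L^2$ norm of either term is $\lesssim\int\min(1,\jb k/N)^2\jb k^{-4}dk\lesssim N^{-1}$.

\smallskip
$\bullet$ \emph{Infinite volume.} By \eqref{gauss} and \eqref{s1}, the fields $\jb x^{-2}Z$ and $\jb x^{-2}h$ are bounded in $L^2(\Omega;H^{-1})$. So the pairs $(Z,h)$ are tight in $\X^2$, and so are the $\rho_L$ in $\X$. If $\rho_{L_j}\to\rho$, take a limit point of the pairs. The bounds \eqref{s1} and \eqref{s3} pass to the limit by lower semicontinuity.

The map $u\mapsto\partial^\alpha W*|P_Nu|^2(x)$ is continuous on $\X$, and $\sigma_{N,L}\to\sigma_{N,\infty}$. Hence the bound $\|\partial^\alpha(V_N-V_{N'})(x)\|_2\lesssim N^{-1/2}$, for $N'\ge N$, passes to the limit too. This gives the almost sure convergence in \eqref{defV}, and \eqref{s4}. Since \eqref{s4} is uniform, $\partial^\alpha V[u](x)$ converges in law as $L_j\to\infty$, and \eqref{s2} follows.
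\end{proof}

We will turn moments into suprema as follows. The function $|c_F|$ is bounded by a constant times its convolution with a Gaussian. So if a weight satisfies $\varpi(z+z')\lesssim\jb{z'}^{20}\varpi(z)$, then uniformly in $p$
\begin{equation}\label{sup}
\Big\|\sup_z\varpi(z)|c_F(z)|\Big\|_p\lesssim\Big(\int\varpi(z)^p\,\|c_F(z)\|_p^p\,dz\Big)^{1/p}.
\end{equation}
We use this with $p=\log N$. Then $N^{1/p}=e$, and $|X|\le e^{10}\|X\|_p$ outside an event of probability $N^{-10}$.

\subsection{Integrals along lines}

For a positive measure $\nu$ on $\R^6$ and $0<\ell\le1$, define
\begin{align*}
\M(\nu)&=\sup\Big\{\int|\varphi(x+2tk)|^2d\nu:\ 0\le t\le1,\ \|\varphi\|_{H^5}\le1\Big\},\\
\cN_\ell(\nu)&=\sup\Big\{\int\Big|\int_0^\ell\nabla\varphi(t,x+2tk)\,dt\Big|^2d\nu:\ \|\varphi\|_{L^2(0,\ell;H^5)}\le1\Big\}.
\end{align*}
Both are monotone and subadditive in $\nu$, and $\cN_\ell\le\cN_1$. They are invariant under translation of $\nu$ by $(x_0,k_0)$, as one sees by replacing $\varphi$ with $\varphi(t,x+x_0+2tk_0)$. Hence convolving $\nu$ with a nonnegative integrable function multiplies them by at most its integral.

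\begin{lemm}\label{planes}
Let $d\nu=a(k)\,dx\,dk$. Then $\M(\nu)$ and $\cN_\ell(\nu)$ are at most $\int a\,dk$. Moreover
\[
\int\Big|\int_0^\ell\nabla\varphi(t,x+2tk)\,dt\Big|^2d\nu\lesssim\Big(\sup_\Pi\int_\Pi a\Big)\|\varphi\|^2_{L^2(0,\ell;H^1)},
\]
where $\Pi$ runs over the affine planes of $\R^3$.
\end{lemm}

\begin{proof}
The first claim follows from the Cauchy--Schwarz inequality. For the second, extend $\varphi$ by zero and let $\widetilde\varphi(s,q)$ be its space-time Fourier transform. By Plancherel's theorem in $x$, the left-hand side is a constant times
\[
\iint|q|^2\,|\widetilde\varphi(-2k\cdot q,q)|^2a(k)\,dk\,dq .
\]
For fixed $q$, integrate first over the planes orthogonal to $q$. The result is at most $\frac12\sup_\Pi\int_\Pi a$ times $\iint|q|\,|\widetilde\varphi(s,q)|^2ds\,dq$.
\end{proof}

From now on $N$ is a large dyadic number, and
\begin{equation}\label{param}
\lambda=\log N,\qquad R=N^{20},\qquad\theta(x)=\chi(x/R).
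\end{equation}

\begin{prop}\label{rays}
Let the law of $u$ be a Gibbs state, and let $d\nu=\eta_N|c_{\theta u}|^2dz$. Outside an event of probability $O(N^{-10})$,
\[
\M(\nu)\lesssim N\lambda,\qquad\cN_\ell(\nu)\lesssim\lambda(1+\ell\lambda)^3\quad\text{for all }0<\ell\le1 .
\]
\end{prop}

\begin{proof}
Write $u=Z+h$ as in Proposition \ref{static}. By \eqref{matrix}, the coefficients of $\theta Z$ and $\theta h$ satisfy the bounds in \eqref{gauss} and \eqref{s3} with an extra factor $\jb{x/R}^{-4}$. Apply \eqref{sup} with $p=\lambda$. Outside an event of probability $O(N^{-10})$,
\begin{equation}\label{pointwise}
|c_{\theta Z}|\lesssim\lambda^{1/2}\jb k^{-1}\jb{k/N},\qquad|c_{\theta h}|\lesssim\lambda^{3/2}\jb k^{-2}\jb{k/N}.
\end{equation}
Next, $\int|c_F(x,k)|^2dk=C\int e^{-|y-x|^2}|F(y)|^2dy$. So by \eqref{s1} and homogeneity, the integral of $|c_{\theta h}|^2$ over $(n+[0,1]^3)\times\R^3$ has $L^p$ norm $\lesssim p\jb{n/R}^{-4}$. Summing $p$-th powers, we may also assume that
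\begin{equation}\label{locmass}
\sup_{n\in\Z^3}\int_{(n+[0,1]^3)\times\R^3}|c_{\theta h}|^2dz\lesssim\lambda .
\end{equation}
The bound on $\M(\nu)$ follows from \eqref{pointwise} and Lemma \ref{planes}. For $\cN_\ell$ there are three contributions.

\smallskip
$\bullet$ \emph{The field $h$, with $|k|\ge\lambda$.} The integral of $\lambda^3\jb k^{-4}\mathbf1_{|k|\ge\lambda}$ over any plane is $\lesssim\lambda$. We conclude by \eqref{pointwise} and Lemma \ref{planes}.

\smallskip
$\bullet$ \emph{The field $h$, with $|k|\le\lambda$.} If $x\in n+[0,1]^3$ and $t\le\ell$, then $x+2tk$ lies in the ball $B(n,2+2\ell\lambda)$. By \eqref{locmass} and Sobolev embedding, the contribution is
\[
\lesssim\ell\lambda\int_0^\ell\sum_n\sup_{B(n,2+2\ell\lambda)}|\nabla\varphi(t)|^2dt\lesssim\lambda(1+\ell\lambda)^3\|\varphi\|^2_{L^2H^5}.
\]

\smallskip
$\bullet$ \emph{The field $Z$.} Here \eqref{pointwise} would give $\lambda^2$, which is too large, so we use independence. Choose a real $\vartheta\in C_c^\infty((-1,1)^3)$ with $\sum_n\vartheta(\cdot-n)^2=1$. The functions
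\[
\phi_j(y)=(2\pi)^{-3/2}\vartheta(y-x_j)e^{ik_j\cdot y},\qquad j=(x_j,k_j)\in\Z^6,
\]
form a Parseval frame of $L^2(\R^3)$. Hence $Z$ has the law of $\sum_j\gamma_jH^{-1/2}\phi_j$, with independent standard complex Gaussians $\gamma_j$. The coefficient $c_{\phi_j}(z)$ decays rapidly in $z-j$, so \eqref{matrix} gives
\[
|\jb{g_z,\theta H^{-1/2}\phi_j}|\lesssim\jb{x_j/R}^{-4}\jb{k_j}^{-1}\jb{z-j}^{-20}.
\]
By the Cauchy--Schwarz inequality,
\[
\eta_N|c_{\theta Z}|^2\lesssim\sum_j|\gamma_j|^2a_j\jb{z-j}^{-10},\qquad a_j=\jb{x_j/R}^{-8}\jb{k_j}^{-2}\eta_N(k_j).
\]
The right-hand side is the convolution of an atomic measure with $\jb\cdot^{-10}$. It is therefore enough to prove that $\|\sum_j|\gamma_j|^2Q_j\|\lesssim\lambda$, where $Q_j$ is the nonnegative operator on $L^2(0,1;H^5)$ with quadratic form
\[
a_j|J_\varphi(j)|^2,\qquad J_\varphi(x,k)=\int_0^1\nabla\varphi(t,x+2tk)\,dt .
\]

Each $Q_j$ has rank at most $3$ and norm $\lesssim a_j\le1$. So $Q=\sum_jQ_j$ has trace $\lesssim R^3N$. By Sobolev embedding in $\R^6$,
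\[
\sum_ja_j|J_\varphi(j)|^2\lesssim\sum_{|\alpha|\le4}\int\jb k^{-2}\eta_N(k)\,|\partial^\alpha J_\varphi(z)|^2dz .
\]
A derivative of $J_\varphi$ in $x$ or $k$ replaces $\varphi$ by $\partial\varphi$ or $2t\partial\varphi$. The integral of $\jb k^{-2}\eta_N$ over any plane is $\lesssim\lambda$. Thus Lemma \ref{planes} gives $\|Q\|\lesssim\lambda$.

We now use Tropp's inequality \cite[Lemma 3.4]{Tropp}: for finitely many independent Hermitian random matrices $X_j$,
\[
\E\tr\exp\Big(\sum_jX_j\Big)\le\tr\exp\Big(\sum_j\log\E e^{X_j}\Big).
\]
Fix a constant $s>0$ with $s\|Q_j\|\le1/2$ for all $j$. Then
\[
\log\E e^{s|\gamma_j|^2Q_j}=-\log(1-sQ_j)\le2sQ_j .
\]
Apply the inequality to a finite partial sum, on the span of the ranges of its terms, and subtract the dimension from both sides. By monotone convergence,
\[
\E\Big(e^{s\|\sum_j|\gamma_j|^2Q_j\|}-1\Big)\le\tr(e^{2sQ}-1)\le2s\,e^{2s\|Q\|}\tr Q\le N^C .
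\]
Markov's inequality gives $\|\sum_j|\gamma_j|^2Q_j\|\lesssim\lambda$ outside an event of probability $N^{-10}$.
\end{proof}

\section{Deterministic estimates in phase space}\label{sec3}

Let $0<\ell\le1$, and let $V,V'$ be real potentials which belong to $L^1(0,\ell;C^n_b(\R^3))$ for every $n$. Denote by $S(t,s)$ and $S'(t,s)$ the propagators of $H+V(t)$ and $H+V'(t)$. They are unitary on $L^2$ and bounded on every Sobolev space.

\begin{prop}\label{response}
There is an integer $n_0$ with the following property. Assume $N^{-1}\le\ell\le1$, and set
\[
\Lambda=1+\int_0^\ell\big(\|V(t)\|_{C^{n_0}}+\|V'(t)\|_{C^{n_0}}\big)dt .
\]
Let $f\in H^{-1}(\R^3)$, $v'(s)=S'(s,0)f$ and $d\nu=\eta_N|c_f|^2dz$. Let $\delta,\varphi$ belong to $L^2(0,\ell;H^n)$ for every $n$. Then
\begin{multline*}
\Big|\iint_{0<s<t<\ell}\big\langle v'(s),\big[\delta(s),S(t,s)^*P_N\varphi(t)P_NS(t,s)\big]v'(s)\big\rangle\,ds\,dt\Big|\\
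\lesssim\Lambda^{n_0}\,\ell\,\Big(\cN_\ell(\nu)+\frac{\M(\nu)}N\Big)\|\delta\|_{L^2H^{n_0}}\|\varphi\|_{L^2H^{n_0}} .
\end{multline*}
\end{prop}

We first collect the tools for the proof.

\subsection{The interaction picture}

We identify operators with their Weyl symbols. For a function $\varphi(t,x)$, the operator $e^{itH}\varphi(t)e^{-itH}$ has symbol
\[
\varphi^\sh(t)(x,k)=\varphi(t,x+2tk).
\]
The operator $\U(t,s)=e^{itH}S(t,s)e^{-isH}$ solves $i\partial_t\U=V^\sh(t)\U$. We define $\U'$ in the same way.

\begin{lemm}\label{beals}
For each $\alpha$ there is $n$ such that, for $s,t\in[0,\ell]$, the symbol of $\U(t,s)$ satisfies
\[
\|\partial^\alpha\U(t,s)\|_{L^\infty}\lesssim\Big(1+\int_0^\ell\|V\|_{C^n}\Big)^n .
\]
A bound of the same form holds for the operator norm of $S(t,s)$ with respect to
\[
\|F\|_*=\sup_z\jb k^{-1}|c_F(z)| .
\]
\end{lemm}

\begin{proof}
We use Beals' theorem (\cite{Beals}, \cite[Section 8.1]{Zworski}). It bounds each derivative of a Weyl symbol by the $L^2$ operator norms of finitely many iterated commutators of the operator with $x$ and $\nabla$.

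Such a commutator of $V^\sh(t)$ equals $(2t)^{j}(\partial^\beta V)^\sh(t)$ up to a unimodular factor, so its norm is $\lesssim\|\partial^\beta V(t)\|_{L^\infty}$. Since $\U$ is unitary, Duhamel's formula and induction bound a commutator of $\U$ of order $n$ by $C(1+\int\|V\|_{C^n})^n$. This proves the first claim.

The second follows from \eqref{matrix} and the explicit bound, valid for $|t|\le1$,
\[
|\jb{g_z,e^{-itH}g_{z'}}|\lesssim\exp\big(-c|x-x'-2tk'|^2-c|k-k'|^2\big).\qedhere
\]
\end{proof}

\subsection{Product rules}

For $|\sigma|\le1$ let $a\star_\sigma b$ be the Moyal product with parameter $\sigma$, that is the restriction to $z=z'$ of
\[
\exp\Big(\frac{i\sigma}2(\nabla_x\cdot\nabla_{k'}-\nabla_k\cdot\nabla_{x'})\Big)a(z)b(z').
\]
Then $\star=\star_1$ corresponds to composition, and $a\star_{-1}b=b\star a$. Differentiating in $\sigma$, we get
\begin{equation}\label{comm}
[a,b]=\frac i2\int_{-1}^1\big(\nabla_xa\star_\sigma\nabla_kb-\nabla_ka\star_\sigma\nabla_xb\big)\,d\sigma ,
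\end{equation}
with summation over the three components.

The product $(a\star_\sigma b)(z)$ is the oscillatory integral of $a(z+\sigma z_1)b(z+z_2)$ against a fixed nondegenerate bilinear phase in $(z_1,z_2)$, see \cite[Chapter 4]{Zworski}. Write $|a|_r=\sum_{|\alpha|\le r}|\partial^\alpha a|$. Integration by parts gives, for each $r$, an $r'$ such that
\begin{equation}\label{moyal}
|a\star_\sigma b|_r(z)\lesssim\iint\jb{z_1}^{-50}\jb{z_2}^{-50}\,|a|_{r'}(z+\sigma z_1)\,|b|_{r'}(z+z_2)\,dz_1dz_2 .
\end{equation}

Let $\omega=\jb\cdot^{-20}*|c_f|^2$. We use the four norms
\begin{align*}
\|a\|_{(\infty)}&=\||a|_r\|_{L^\infty},&\|a\|_{(1)}&=\||a|_r\|_{L^1(\omega\,dz)},\\
\|a\|_{(-)}&=\||a|_r\|_{L^2(\omega\eta_Ndz)},&\|a\|_{(+)}&=\||a|_r\|_{L^2(\omega\eta_N^{-1}dz)} .
\end{align*}
We leave $r$ out of the notation. An inequality between such norms means that for each $r$ on the left it holds with some $r'$ on the right. We chain only a fixed number of these inequalities, and this determines $n_0$.

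A translation by $z'$ changes each of the weights by a factor $\lesssim\jb{z'}^{30}$, uniformly in $N$ and $f$. So \eqref{moyal} and H\"older's inequality give the following rules, with the factors in either order.
\begin{itemize}
\item[(P1)] $\|a\star_\sigma b\|\lesssim\|a\|_{(\infty)}\|b\|$ for each of the four norms.
\item[(P2)] $\|a\star_\sigma b\|_{(1)}\lesssim\|a\|_{(-)}\|b\|_{(+)}$.
\item[(P3)] $\|\psi\star a\|_{(+)}\lesssim\|a\|_{(-)}$ for $\psi=\chi_N$ and $\psi=N\nabla\chi_N$.
\item[(P4)] $\|\chi_N\star(a\star_\sigma b)\star\chi_N\|_{(1)}\lesssim\|a\|_{(-)}\|b\|_{(-)}$.
\end{itemize}
In the last two rules we used $|\chi_N|_r+|N\nabla\chi_N|_r\lesssim\eta_N$.

For each of the four norms set
\[
\|a\|^\flat=\|\nabla_xa\|+\ell^{-1}\|\nabla_ka\| .
\]
Then $\|a\|^\flat\lesssim\ell^{-1}\|a\|$. Each term of \eqref{comm} has one derivative in $x$ and one in $k$, so
\begin{equation}\label{gain}
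\|[a,b]\|\lesssim\ell\,\|a\|^\flat_{(\infty)}\|b\|^\flat,\qquad\|[a,b]\|_{(1)}\lesssim\ell\,\|a\|_{(-)}^\flat\|b\|_{(+)}^\flat .
\end{equation}

Finally, \eqref{matrix} and the inequality $2|c_f(z)c_f(z')|\le|c_f(z)|^2+|c_f(z')|^2$ give
\begin{equation}\label{expect}
|\jb{f,\Op(a)f}|\lesssim\|a\|_{(1)} .
\end{equation}
Since $\omega\eta_N\lesssim\jb\cdot^{-10}*\nu$, we also have
\begin{equation}\label{smoothed}
\cN_\ell(\omega\eta_Ndz)\lesssim\cN_\ell(\nu),\qquad\M(\omega\eta_Ndz)\lesssim\M(\nu).
\end{equation}

\subsection{Proof of Proposition \ref{response}}

Normalise $\delta$ and $\varphi$ in $L^2H^{n_0}$. Put $\M=\M(\nu)$ and $B^2=\cN_\ell(\nu)+\M/N$. Let $b(t)=\|V(t)\|_{C^{n_0}}+\|V'(t)\|_{C^{n_0}}$. Since $\nabla_kV^\sh(t)=2t\nabla_xV^\sh(t)$ and $t\le\ell$,
\begin{equation}\label{Vflat}
\|V^\sh(t)\|_{(\infty)}^\flat+\|V'^\sh(t)\|_{(\infty)}\lesssim b(t).
\end{equation}
Define $\varphi_N(t)=\chi_N\star\varphi^\sh(t)\star\chi_N$ and
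\[
A(s)=\int_s^\ell\U(t,s)^*\varphi_N(t)\,\U(t,s)\,dt,\qquad K(r)=\int_r^\ell[\delta^\sh(s),A(s)]\,ds .
\]
The quantity to be estimated is $\jb{f,\mathcal Qf}$, where
\begin{align*}
\mathcal Q&=\int_0^\ell\U'(s,0)^*[\delta^\sh(s),A(s)]\,\U'(s,0)\,ds\\
&=K(0)+i\int_0^\ell\U'(s,0)^*[V'^\sh(s),K(s)]\,\U'(s,0)\,ds .
\end{align*}
The second line is an integration by parts. By \eqref{expect}, (P1) and Lemma \ref{beals}, it suffices to prove
\begin{equation}\label{goal}
\sup_{0\le r\le\ell}\|K(r)\|_{(1)}\lesssim\Lambda^C\ell B^2 .
\end{equation}

\smallskip
$\bullet$ \emph{The free integrals.} Put
\[
G(r,s)=\int_r^s\delta^\sh(t)\,dt,\qquad F_0(s)=\int_s^\ell\varphi^\sh(t)\,dt,\qquad F(s)=\chi_N\star F_0(s)\star\chi_N .
\]
Apply the definition of $\cN_\ell$ and \eqref{smoothed} to the derivatives of $\delta$ and $\varphi$, multiplied by bounded functions of $t$. Using $t\le\ell$ for the $k$-derivative, we get
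\begin{equation}\label{GF}
\|G(r,s)\|^\flat_{(-)}+\|F_0(s)\|_{(-)}^\flat\lesssim B .
\end{equation}
Likewise, the definition of $\M$ gives
\begin{equation}\label{mass}
\|\delta^\sh(t)\|_{(-)}\lesssim\M^{1/2}\|\delta(t)\|_{H^{n_0}},\qquad\|\varphi^\sh(t)\|_{(-)}\lesssim\M^{1/2}\|\varphi(t)\|_{H^{n_0}} .
\end{equation}
In particular $\|F_0(s)\|_{(-)}\lesssim(\ell\M)^{1/2}$. When $\nabla_k$ falls on $\chi_N$ it gains a factor $N^{-1}$. So (P3) and $\ell N\ge1$ give
\begin{equation}\label{Fflat}
\|F(s)\|_{(+)}^\flat\lesssim B+(\ell N)^{-1}(\ell\M)^{1/2}\lesssim B .
\end{equation}

\smallskip
$\bullet$ \emph{The contribution of $A_1=A-F$.} We have $\partial_sA_1=-i[V^\sh,A]$ and $A_1(\ell)=0$. Hence
\[
A_1(s)=i\int_s^\ell\U(t,s)^*[V^\sh(t),F(t)]\,\U(t,s)\,dt .
\]
By \eqref{gain}, \eqref{Vflat}, \eqref{Fflat} and Lemma \ref{beals}, we get $\|A_1(s)\|_{(+)}\lesssim\Lambda^C\ell B$. Therefore $\|A(s)\|^\flat_{(+)}\lesssim\Lambda^CB$. A second use of \eqref{gain} gives
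\[
\|\partial_sA_1(s)\|^\flat_{(+)}\lesssim\ell^{-1}\|[V^\sh(s),A(s)]\|_{(+)}\lesssim b(s)\Lambda^CB .
\]
Since $G(r,r)=0$ and $A_1(\ell)=0$,
\[
\int_r^\ell[\delta^\sh(s),A_1(s)]\,ds=-\int_r^\ell[G(r,s),\partial_sA_1(s)]\,ds .
\]
By \eqref{gain} and \eqref{GF}, the norm $\|\cdot\|_{(1)}$ of this symbol is $\lesssim\Lambda^C\ell B^2$.

\smallskip
$\bullet$ \emph{The contribution of $F$.} It is the integral over $r<s<t<\ell$ of
\begin{multline*}
[\delta^\sh(s),\varphi_N(t)]=\chi_N\star[\delta^\sh(s),\varphi^\sh(t)]\star\chi_N\\
+[\delta^\sh(s),\chi_N]\star\varphi^\sh(t)\star\chi_N+\chi_N\star\varphi^\sh(t)\star[\delta^\sh(s),\chi_N].
\end{multline*}
By \eqref{comm} and (P3), which holds equally for $\star_\sigma$, we have $\|[\delta^\sh,\chi_N]\|_{(+)}\lesssim N^{-1}\|\delta^\sh\|_{(-)}$. With (P2) and \eqref{mass}, the last two terms contribute $\lesssim\ell\M/N$.

For the first term, \eqref{comm} reads
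\[
[\delta^\sh(s),\varphi^\sh(t)]=i(t-s)\int_{-1}^1\nabla_x\delta^\sh(s)\star_\sigma\nabla_x\varphi^\sh(t)\,d\sigma .
\]
Writing $t-s=\int\mathbf 1_{s<t'<t}\,dt'$ separates the two time integrals:
\[
\iint_{r<s<t<\ell}[\delta^\sh(s),\varphi^\sh(t)]\,ds\,dt=i\int_{-1}^1\int_r^\ell\nabla_xG(r,t')\star_\sigma\nabla_xF_0(t')\,dt'\,d\sigma .
\]
By (P4) and \eqref{GF}, this term contributes $\lesssim\ell B^2$. This proves \eqref{goal}. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec4}

It is enough to show that $u=u'$ on $[0,T]$, for some $T>0$ depending only on $W$ and $\kappa$. Indeed the class of $\rho$-solutions is stable under time translations. It is also stable under $u(t)\mapsto\overline u(-t)$, since the measures $\rho_L$ are invariant under conjugation.

Write $V(t)=V[u(t)]$ and $V'(t)=V[u'(t)]$. We keep the notation \eqref{param}. Let $0<\eps<1$ be a constant, to be chosen below, and put
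\[
\tau=\eps/\lambda,\qquad t_j=j\tau,\qquad I_j=[t_j,t_{j+1}].
\]
We only consider indices $j\ge0$ with $t_{j+1}\le1$, and we take $N$ large in terms of $\eps$.

Let $\widetilde\theta=\chi(\cdot/2R)$, which equals $1$ on the support of $\theta$. Let $S$ and $S'$ be the propagators of $H+\widetilde\theta V$ and $H+\widetilde\theta V'$. Define
\[
v(t)=S(t,0)\,\theta u(0),\qquad v'(t)=S'(t,0)\,\theta u(0),\qquad\delta=\widetilde\theta\,(V-V').
\]
Almost surely $\theta u(0)\in H^{-1}$, and by \eqref{s2} the potentials have the regularity required in Section \ref{sec3}.

\subsection{A good event}

\begin{lemm}\label{good}
There is an event $\Omega_N$ of probability $1-O(N^{-9})$ on which the following hold, with constants independent of $\eps$.
\begin{enumerate}
\item[(a)] For all $j$, $\int_{I_j}\big(\|\widetilde\theta V\|_{C^{n_0}}+\|\widetilde\theta V'\|_{C^{n_0}}\big)dt\lesssim1$.
\item[(b)] For $t\in\bigcup_jI_j$, $\|v(t)-\theta u(t)\|_*+\|v'(t)-\theta u'(t)\|_*\le N/R$.
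\item[(c)] For all $j$ and $0<\ell\le1$, the measure $d\nu_j=\eta_N|c_{v'(t_j)}|^2dz$ satisfies
\[
\cN_\ell(\nu_j)+\M(\nu_j)/N\lesssim\lambda(1+\ell\lambda)^3 .
\]
\end{enumerate}
\end{lemm}

\begin{proof}
Take $p=\lambda$. By \eqref{s2} and the embedding $W^{1,p}\subset L^\infty$, the $L^p(\Omega)$ norm of $\|\widetilde\theta V(t)\|_{C^{n_0}}$ is $\lesssim R^{3/p}p\lesssim\lambda$. By Minkowski's inequality, the integral in (a) has $L^p$ norm $\lesssim\tau\lambda\le1$. There are at most $N$ intervals, so Markov's inequality gives (a).

The function $\theta u$ solves $i\partial_t(\theta u)=(H+\widetilde\theta V)\theta u+[\theta,H]u$. Hence
\[
\theta u(t)-v(t)=-i\int_0^tS(t,s)[\theta,H]u(s)\,ds .
\]
By \eqref{matrix}, \eqref{gauss} and \eqref{s3},
\[
\|c_{[\theta,H]u(s)}(x,k)\|_p\lesssim R^{-1}p^{3/2}\jb{x/R}^{-4}.
\]
We apply \eqref{sup} with $\varpi=\jb k^{-1}$. Outside an event of probability $N^{-10}$, it gives $\int_0^1\|[\theta,H]u\|_*ds\lesssim\lambda^{3/2}/R$. By (a) and Lemma \ref{beals}, for which we may assume $n_0$ large enough, the norm of $S(t,s)$ with respect to $\|\cdot\|_*$ is $\lesssim(\lambda/\eps)^C$. The same holds for $u'$, and (b) follows.

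For (c), apply Proposition \ref{rays} to each $u'(t_j)$, which has law $\rho$. By (b), passing from $\theta u'(t_j)$ to $v'(t_j)$ costs a factor $2$ and adds a measure with density at most $2(N/R)^2\jb k^2\eta_N(k)$. Its integral in $k$ is $O(N^7/R^2)$, so it is harmless by Lemma \ref{planes}.
\end{proof}

\subsection{The difference of the densities}

Let
\[
\Gamma=W*\big(|P_Nv|^2-|P_Nv'|^2\big).
\]

\begin{lemm}\label{volterra}
On $\Omega_N$, for every $j$,
\[
\|\Gamma\|_{L^2(I_j;H^{n_0})}\lesssim\eps\sum_{l\le j}(j-l+1)^{n_0+4}\|\delta\|_{L^2(I_l;H^{n_0})} .
\]
\end{lemm}

\begin{proof}
Let $\psi$ be real, supported in $I_j\times\R^3$, with $\|\psi\|_{L^2H^{-n_0}}\le1$. Put $\varphi=W*\psi$, so that $\|\varphi\|_{L^2H^{n_0}}\lesssim1$. The function $W$ is even, because $W$ and $\widehat W$ are real.

The path $s\mapsto S(t,s)v'(s)$ joins $v(t)$ to $v'(t)$, and its derivative is $iS(t,s)\delta(s)v'(s)$. Differentiating the quadratic form of $P_N\varphi(t)P_N$ along this path, we find
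\[
\iint\psi\,\Gamma\,dx\,dt=i\iint_{0<s<t}\big\langle v'(s),\big[\delta(s),S(t,s)^*P_N\varphi(t)P_NS(t,s)\big]v'(s)\big\rangle\,ds\,dt .
\]
Consider the part of the integral where $s\in I_l$, with $l\le j$, and put $d=j-l+1$. Apply Proposition \ref{response} on $[t_l,t_{j+1}]$, with $f=v'(t_l)$ and with $\delta\mathbf1_{I_l}$ in place of $\delta$. Here $\ell=d\tau\ge N^{-1}$ and $\ell\lambda\le d$. By Lemma \ref{good}, $\Lambda\lesssim d$, and this part is
\[
\lesssim d^{n_0}\cdot d\tau\cdot\lambda d^3\,\|\delta\|_{L^2(I_l;H^{n_0})}=\eps\,d^{n_0+4}\|\delta\|_{L^2(I_l;H^{n_0})} .
\]
We sum over $l$ and take the supremum over $\psi$.
\end{proof}

\begin{lemm}\label{compare}
For $t\in\bigcup_jI_j$, $|x|\le R/2$ and $|\alpha|\le n_0$,
\[
\big\|\partial^\alpha\big(V-V'-\mathbf 1_{\Omega_N}\Gamma\big)(t,x)\big\|_2\lesssim N^{-1/2}.
\]
\end{lemm}

\begin{proof}
The complement of $\Omega_N$ contributes $O(N^{-2})$, by \eqref{s2} and H\"older's inequality. By \eqref{s4}, we may replace $V-V'$ by $W*(|P_Nu|^2-|P_Nu'|^2)$. It remains to compare $W*|P_Nv|^2$ with $W*|P_Nu|^2$ on $\Omega_N$, and likewise for $u'$. We have
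\[
P_Nv-P_Nu=P_N(v-\theta u)-P_N\big((1-\theta)u\big).
\]
Note that $|P_Ng_z(y)|\lesssim\jb{y-x}^{-4}\eta_N(k)$ for $z=(x,k)$. By Lemma \ref{good}(b), the first term is thus uniformly $O(N^5/R)$. For the same reason $P_Nu(y)$ and $P_N((1-\theta)u)(y)$ are $O(N^3)$ in $L^4(\Omega)$, uniformly in $y$.

If $|y|\le3R/4$, the kernel of $P_N$ centred at $y$, multiplied by $1-\theta$, is $O(R^{-1})$ in every Schwartz seminorm centred at $y$. So there the second term is $O(R^{-1})$ in $L^4(\Omega)$. The region $|y|>3R/4$ is at distance $R/4$ from the point where we evaluate the convolution, and $W$ decays rapidly. Altogether the error is $O(N^8/R)$ in $L^2(\Omega)$.
\end{proof}

\subsection{Conclusion}

Since the pair $(u,u')$ is homogeneous, the numbers
\[
y_j=\Big(\sum_{|\alpha|\le n_0}\int_{I_j}\E\,|\partial^\alpha(V-V')(t,x)|^2dt\Big)^{1/2}
\]
do not depend on $x$. They are finite by \eqref{s2}, and
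\[
\big\|\,\|\delta\|_{L^2(I_l;H^{n_0})}\big\|_2\lesssim R^{3/2}y_l .
\]
Average the definition of $y_j^2$ over $|x|\le R/2$, and use Lemmas \ref{compare} and \ref{volterra}. The powers of $R$ cancel, and we obtain
\[
y_j\le C_0\,\eps\sum_{l\le j}(j-l+1)^{n_0+4}y_l+C_0N^{-1/2},
\]
with $C_0$ independent of $\eps$ and $N$.

Fix $\eps$ so that $C_0\eps\sum_{d\ge0}(d+1)^{n_0+4}e^{-d}\le1/2$. Then $\max_je^{-j}y_j\le2C_0N^{-1/2}$. Let $T=\eps/4$. The intervals $I_j$ with $j\le\lambda/4$ cover $[0,T]$, and for those $y_j\lesssim N^{-1/4}$. Hence, for every $x$,
\[
\int_0^T\E\,|(V-V')(t,x)|^2dt\lesssim N^{-1/2}\log N .
\]
Letting $N\to\infty$, we get $V=V'$ almost everywhere on $[0,T]\times\R^3$, almost surely.

It follows that $v=v'$ on $[0,T]$, for each $N$. By Lemma \ref{good}(b), on $\Omega_N$ we have $\|\theta(u-u')(t)\|_*\le N/R$ for $t\in[0,T]$. Almost surely $\Omega_N$ holds for all large dyadic $N$, by the Borel--Cantelli lemma. So $c_{u(t)}=c_{u'(t)}$, and $u=u'$ on $[0,T]$. \qed

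\section{Proof of Theorem \ref{thm2}}\label{sec5}

We first produce solutions by compactness, following the scheme of \cite{BTT}.

\begin{lemm}\label{compact}
Let $L_j\to\infty$ and $\rho_{L_j}\to\rho$, and let $u_j$ be $\rho_{L_j}$-solutions. Then the $u_j$ are tight in $C(\R;\X)$, and every limit point is a $\rho$-solution.
\end{lemm}

\begin{proof}
By \eqref{matrix}, \eqref{gauss} and Proposition \ref{static}, the coefficients of $u_j(t)$ and of $V[u_j(t)]u_j(t)$ are $O(\jb k^{-1})$ in $L^2(\Omega)$. So $\jb x^{-2}u_j(t)$ and $\jb x^{-2}\partial_tu_j(t)$ are bounded in $L^2(\Omega;H^{-3})$, uniformly in $t$ and $j$. The space $\jb x^2H^{-3}$ embeds compactly in $\X$, so tightness follows from Ascoli's theorem.

A limit point $u$ is homogeneous, and $u(t)$ has law $\rho$. For $\psi\in C_c^\infty(\R\times\R^3)$ consider
\[
\mathcal E_N(u)=\big\langle\psi,\,i\partial_tu-Hu-V_N[u]u\big\rangle .
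\]
This is a continuous function of $u\in C(\R;\X)$ and of the constant $\sigma_{N,L}$. By the equation and \eqref{s4}, $\E|\mathcal E_N(u_j)|\lesssim_\psi N^{-1/2}$. Hence $\E|\mathcal E_N(u)|\lesssim_\psi N^{-1/2}$. We let $N\to\infty$ and use \eqref{s4} for $\rho$. Letting $\psi$ run over a countable dense set, we see that $u$ solves the equation almost surely.
\end{proof}

By Lemmas \ref{finite} and \ref{compact}, a $\rho$-solution exists. We now use the argument of Yamada and Watanabe \cite{YW}.

Let $\mathbf P$ and $\mathbf P'$ be the laws of two $\rho$-solutions. Let $\mathbf P_f$ and $\mathbf P'_f$ be their conditional laws given the initial value $f$. Fix $y\in\R^3$. By homogeneity and uniqueness of disintegrations, for $\rho$-almost every $f$ the measure $\mathbf P_{f(\cdot+y)}$ is the translate of $\mathbf P_f$ by $y$. The same holds for $\mathbf P'$. Hence
\[
\int\mathbf P_f\otimes\mathbf P_f'\,d\rho(f)
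\]
is the law of a homogeneous pair of $\rho$-solutions with the same initial value. By Theorem \ref{thm1} it is carried by the diagonal. So for almost every $f$, the measures $\mathbf P_f$ and $\mathbf P'_f$ are the same Dirac mass. We call its atom $\Phi f$.

This proves (i) and (iii), as well as the invariance of $\rho$ and the commutation with translations. If $f$ has law $\rho$, then $t\mapsto\Phi_{t+s}f$ is a $\rho$-solution with initial value $\Phi_sf$. By (iii), it equals $\Phi(\Phi_sf)$ almost surely. This completes the proof of (ii).

The convergence in law in (iv) follows from Lemma \ref{compact} and (iii). Suppose moreover that $u_j(0)\to f$ in probability. The pairs $(u_j,\Phi f)$ are tight. Any limit point is a pair of $\rho$-solutions with the same initial value, and by (iii) its two components coincide. Hence $u_j-\Phi f\to0$ in probability. \qed

\appendix
\section{Stationary processes in finite volume}\label{app}

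The following facts are standard. In this appendix constants may depend on $L$.

\begin{lemm}\label{finite}
Let $10\le L<\infty$.
\begin{enumerate}
\item[(i)] There exists a $\rho_L$-solution.
\item[(ii)] There is a pair $(Z(t),h(t))_{t\in\R}$, stationary in $t$ and homogeneous in $x$, such that $Z(t)$ has law $\mu_L$, $u(t)=Z(t)+h(t)$ has law $\rho_L$, and
\[
h(t)=-\int_{-\infty}^te^{-(t-s)H}\big(V[u]u\big)(s)\,ds .
\]
All moments of $\|h(t)\|_{H^1(\T^3_L)}$ and of $\|\partial_th(t)\|_{H^{-1}(\T^3_L)}$ are finite.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\Pi_M$ be the projector on the frequencies $|k|\le M$. On its range put
\[
r_M=|u|^2-\E|\Pi_MZ_L(0)|^2,\qquad V^M=W*r_M-\kappa ,
\]
and let $\rho^M$ be the Gibbs measure of the Hamiltonian
\[
\int_{\T_L^3}\Big(\overline u\,Hu+\frac12r_M\,W*r_M-\kappa r_M\Big).
\]
Consider the densities of $\rho^M$ with respect to the law of $\Pi_MZ_L$, evaluated at $\Pi_MZ_L$. They converge in probability to $d\rho_L/d\mu_L$, and they are bounded uniformly in $M$, since $\widehat W\ge0$ and $\widehat W(0)>0$. So $\rho^M\to\rho_L$, and the Gaussian bounds transfer to $\rho^M$. In particular $V^Mu$ has bounded moments in $H^{-3/4}(\T_L^3)$, and $\|\partial^\alpha(V^M-V_N[u])(x)\|_2\lesssim N^{-1/2}$ for $M\ge2N$.

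(i) The Galerkin system $i\partial_tu=Hu+\Pi_M(V^Mu)$ conserves mass and energy. It is therefore global, and it preserves $\rho^M$ by Liouville's theorem. It commutes with translations. The bounds above are those used in the proof of Lemma \ref{compact}. That proof shows that the solutions with initial law $\rho^M$ are tight, and that their limit points are $\rho_L$-solutions.

(ii) The finite-dimensional gradient diffusion
\[
du=-\big(Hu+\Pi_M(V^Mu)\big)dt+\sqrt2\,\Pi_M\,dB,
\]
driven by a complex cylindrical Brownian motion, has invariant measure $\rho^M$. Take a stationary solution on $\R$, and let $Z$ be the stationary solution of $dZ=-HZ\,dt+\sqrt2\,\Pi_MdB$. Then $h=u-Z$ solves $\partial_th+Hh=-\Pi_M(V^Mu)$, and $(Z,h)$ is stationary and homogeneous.

As $M\to\infty$, the processes $Z$ converge in law to the stationary Ornstein--Uhlenbeck process. The processes $h$ are tight, and we pass to the limit in their equation as in Lemma \ref{compact}. This gives \eqref{heat}, and stationarity gives the integral formula. The moment bounds follow, since the norm of $e^{-sH}$ from $H^{-3/4}$ to $H^1$ is $\lesssim s^{-7/8}e^{-s/2}$.
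\end{proof}

\end{document}
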